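\documentclass[oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{teo}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{defn}[equation]{Definition}
\newtheorem{situation}[equation]{Situation}
\newtheorem{rmk}[equation]{Remark}
\newtheorem*{mainteo}{Theorem}
\DeclareMathOperator{\DT}{DT}
\DeclareMathOperator{\PT}{PT}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\loc}{loc}
\newcommand{\exc}{\mathrm{exc}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\pt}{\mathrm{pt}}
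\newcommand{\fix}{\mathrm{f}}
\newcommand{\mov}{\mathrm{m}}
\renewcommand{\O}{\mathcal O}
\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\LL}{\mathbb L}
\newcommand{\M}{\mathfrak M}
\newcommand{\N}{\mathfrak N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\p}{\mathsf p}
\newcommand{\e}{\mathsf e}

\begin{document}
\title{Descendent Donaldson-Thomas Invariants and Flops}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We compare the Donaldson-Thomas invariants, with arbitrary descendent insertions, of two smooth projective threefolds related by a flop. The threefolds need not be Calabi-Yau and the flop is arbitrary. The two generating series agree after an explicit change of variables. This extends the formula of Toda and Calabrese, proves a conjecture of Ke, and shows that $K$-equivalent threefolds have equivalent Donaldson-Thomas theories. We prove the same formula for stable pairs.
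\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

How does the Donaldson-Thomas (DT) theory of a smooth projective threefold change under a flop
\[ Y\xrightarrow{\ f\ }X\xleftarrow{\ f^+\ }Y^+\ ? \]
When $Y$ is Calabi-Yau the answer is the identity
\[ \DT^\vee_{\exc}(Y)\cdot\DT(Y)=\DT^\vee_{\exc}(Y^+)\cdot\DT(Y^+) \]
of Toda \cite{To} and Calabrese \cite{Ca}. Their proofs depend on the invariants being (weighted) Euler characteristics. On a general threefold the invariants are integrals of tautological classes over virtual cycles of positive dimension. We prove a flop formula for all of these integrals.

We need some notation. Let $\Hilb_Y(\beta,n)$ parameterise subschemes of class $\beta\in H_2(Y,\Z)$ and Euler characteristic $n$, and let $I$ be the universal ideal sheaf. For $\gamma\in H^*(Y)$ let $\p_j(\gamma)$ be $j!$ times the part of $\int_Y\gamma\cdot\ch(I)\in H^*(\Hilb_Y)$ which lies in degrees $2j$ and $2j+1$. Up to indexing and normalisation these are the descendents of \cite{MNOP}. Let $t=\sum_{j\ge0}t_jz^j$, where each $t_j$ is a point of $H^*(Y)$ with formal (super)coordinates. All the invariants are recorded in
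\[ \DT_Y(t):=\sum_{\beta,n}q^{(\beta,n)}\int_{[\Hilb_Y(\beta,n)]^{\vir}}e^{\p(t)},\qquad \p(t):=\sum_j\p_j(t_j). \]

We write $\delta>0$ for the classes of nonzero effective curves contracted by $f$. Let $\DT_0(Y)$ be the part of $\DT_Y(0)$ with $\beta=0$, and $\DT_{\exc}(Y)$ the part with $f_*\beta=0$. Replacing $q^{(\beta,n)}$ by $q^{(-\beta,n)}$ in the latter gives $\DT^\vee_{\exc}(Y)$. Define rational numbers $N_{\delta,k}$ by
\[ \log\frac{\DT_{\exc}(Y)}{\DT_0(Y)}=\sum_{\delta>0,\,k>0}(-1)^{k-1}k\,N_{\delta,k}\,q^{(\delta,k)},\qquad N_{\delta,0}:=N_{\delta,H\cdot\delta}, \]
where $H$ is very ample (the choice turns out not to matter). Define $N^+_{\delta,k}$ in the same way on $Y^+$. Finally, put
\[ \e_{\beta,k}(t):=(-1)^{k-1}q^{(\beta,k)}\exp\Big(-\int_Yt\cdot(\beta+k\,\pt)\Big)\cdot(k\,\pt-\beta). \]
Like $t$, this is a power series in $z$ with values in $H^*(Y)$.

Let $\Phi\colon D(Y)\to D(Y^+)$ be the flop equivalence of \cite{Br}. Let $\Phi^*\colon H^*(Y^+)\to H^*(Y)$ be the transpose of the correspondence by which $\Phi$ acts on Chern characters.

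\begin{mainteo}[Theorem \ref{main}]
For every flop of smooth projective threefolds, and $t=\Phi^*t^+$,
\begin{equation}\label{star}\tag{$\star$}
\DT_Y\Big(t+\sum_{\delta>0,\,k>0}N_{\delta,k}\,\e_{-\delta,k}(t)\Big)
=\DT_{Y^+}\Big(t^++\sum_{\delta>0,\,k\ge0}N^+_{\delta,k}\,\e_{-\delta,k}(t^+)\Big).
\end{equation}
On each side $\delta$ runs over the contracted classes of the threefold in question, and the variables $q^{(\beta,n)}$ are identified via the flop.
\end{mainteo}

For each value of $z$, the substitution has the shape of a Kontsevich-Soibelman transformation \cite{KS}. If the insertions are supported away from the flopping curves, as all classes of degree at least three are, then \eqref{star} collapses to
\[ \DT^\vee_{\exc}(Y)\cdot\DT_Y(t)=\DT^\vee_{\exc}(Y^+)\cdot\DT_{Y^+}(t). \]
So the Calabi-Yau formula holds unchanged on every threefold (Corollary \ref{ke}). Chains of flops give a comparison for all $K$-equivalent threefolds, and in particular for birational smooth minimal models (Corollary \ref{kequiv}). Theorem \ref{pt} is the version for stable pairs.

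As in \cite{To,Ca}, the link between $Y$ and $Y^+$ is a moduli space of perverse ideal sheaves. We reach it from the Hilbert scheme by crossing walls like those of \cite{NN}. On a wall the sheaves have traceless $\Ext^3$, so master spaces carry no obvious virtual class. We use flags to reduce to walls with stabiliser $\CC^*$, where a single higher obstruction is left. We then deform to the normal cone of the fixed locus. This creates a new $\CC^*$-action, for which the last obstruction has weight two and can be divided out. The resulting recursion is solved by a differential equation.

Outside the Calabi-Yau case, flop formulae were proved by degeneration: by Hu and Li \cite{HL} for $(-1,-1)$-curves, and by Ke \cite{Ke} for disjoint curves with normal bundle of type $(-1,-1)$ or $(0,-2)$. Ke's insertions are supported away from the curves. He conjectured that his formulae hold for all flops \cite[Conjecture 1.5]{Ke}, and also for stable pairs. Both conjectures follow from our results. For primary Gromov-Witten invariants the flop formula is due to Li and Ruan \cite{LR}.

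Several of our tools are borrowed. Flags were brought into wall-crossing by Mochizuki \cite{Mo}; see also \cite{NY}. The virtual classes on our flag spaces are modelled on the symmetrised pullback of Kuhn, Liu and Thimm \cite{KLT1,KLT2}, as is the use of Jouanolou's trick. Their descendent wall-crossing formula is for Calabi-Yau categories with a torus action scaling the volume form. Kiem and Li \cite{KL} treated the last obstruction as a cosection, and proved by a blow-up the analogue of Proposition \ref{residue} for symmetric obstruction theories without insertions. We do not consider sheaves of higher rank or contractions of divisors.

\subsubsection*{Outline}
The first section sets up the walls and their moduli stacks. The second constructs virtual classes and computes how they jump across a simple wall. The third derives the main formula. The fourth deals with stable pairs.

\subsubsection*{Conventions}
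We work over $\CC$. Chow groups and cohomology have rational coefficients. A subscript $0$ on $R\Hom$ denotes the traceless part. Superscripts $\fix$ and $\mov$ denote the fixed and moving parts for a $\CC^*$-action, and $\Res_z$ is the coefficient of $z^{-1}$.

\section{Flops}

\subsection{Perverse Coherent Sheaves}

\begin{situation}\label{situation}
Let $Y$ be a smooth projective threefold and $f\colon Y\to X$ a birational morphism to a normal projective variety. Assume that the exceptional locus $C$ is a curve, and that $K_Y$ has degree zero on each of its components. Let $f^+\colon Y^+\to X$ be the flop, with exceptional locus $C^+$. Put $Y^\circ=Y\setminus C=Y^+\setminus C^+$.
\end{situation}

We use the following known facts.
\begin{itemize}
\item $X$ is Gorenstein and terminal, $Rf_*\O_Y=\O_X$ and $\omega_Y=f^*\omega_X$. We fix a trivialisation $\omega$ of $\omega_Y$ on a Zariski neighbourhood of $C$.
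\item For reasons of codimension $H_2(Y,\Z)=H_2(Y^\circ,\Z)=H_2(Y^+,\Z)$. This is our identification of the variables $q^{(\beta,n)}$.
\item $Y^+$ is smooth and projective. There is an isomorphism $\jmath$ between analytic neighbourhoods of $C$ and $C^+$, which covers an involution of the germ of $X$ acting by $-1$ on the local class groups \cite[Example 2.3, Theorem 2.4]{Ko}. In particular $\jmath_*\delta=-\delta$.
\item There is a Fourier-Mukai equivalence $\Phi\colon D(Y)\to D(Y^+)$, with kernel $\O_{Y\times_XY^+}$. It commutes with pushforward to $X$, sends $\O_Y$ to $\O_{Y^+}$, and sends ${}^0\!\Per(Y/X)$ to ${}^{-1}\!\Per(Y^+/X)$ \cite{Br,Ch,VdB}.
\end{itemize}
Here ${}^p\!\Per(Y/X)=\langle{}^p\cF[1],{}^p\cT\rangle$ is the tilt of $\operatorname{Coh}(Y)$ at a torsion pair $({}^p\cT,{}^p\cF)$. The category ${}^{-1}\cF$ consists of the sheaves with $f_*F=0$. Its subcategory ${}^0\cF$ consists of those which receive no nonzero map from a sheaf killed by $Rf_*$.

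Fix a very ample divisor $H$ on $Y$, and let $H_X$ be the pullback of an ample divisor on $X$. A sheaf $F$ is \emph{exceptional} if it is set-theoretically supported on $C$. Its slope is $\chi(F)/(H\cdot[F])\in\mathbb Q\cup\{\infty\}$. Let $\cS_\mu$ be the abelian category of semistable exceptional sheaves of slope $\mu$.

\begin{lem}\label{slopes}
The category ${}^{-1}\cF$ (respectively ${}^0\cF$) consists of the exceptional sheaves all of whose nonzero subsheaves have slope $\le0$ (respectively $<0$).
\end{lem}
\begin{proof}
Quotients of $\O_Y$ have no $R^1f_*$. So a nonzero section of an exceptional sheaf generates a subsheaf with $\chi>0$. Conversely, $\chi>0$ forces a section. This settles $p=-1$. It also shows that the sheaves killed by $Rf_*$ are those of $\cS_0$, which settles $p=0$.
\end{proof}

The \emph{class} of a rank one complex $I$ with trivial determinant is $v=(c_2(I),\chi(\O_Y)-\chi(I))$. The class of a complex $F$ supported on $C$ is $\alpha=(\beta,k)=(c_2(F),-\chi(F))$. We write
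\[ \ch\alpha=\ch(F)=-\beta-k\,\pt,\qquad \ch^\vee\!\alpha=\ch(F^\vee)=k\,\pt-\beta. \]
Classes are additive. An exceptional sheaf with cycle $\delta$ has $\beta=-\delta$.

\begin{defn}
Let $\mu\le0$. A rank one sheaf $I$ is \emph{$\mu$-semistable} if
\begin{enumerate}
\item its torsion subsheaf $I_{\tor}$ is exceptional, and the nonzero subsheaves of $I_{\tor}$ have slope $\le\mu$;
\item its nonzero exceptional quotients have slope $\ge\mu$.
\end{enumerate}
Let $\M_\mu(v)$ be the stack of $\mu$-semistable sheaves of class $v$ with trivialised determinant. Let $M_{\mu-}(v)$ be the locus of those with no nonzero subobject in $\cS_\mu$, and $M_{\mu+}(v)$ the locus of those with no nonzero quotient in $\cS_\mu$.
\end{defn}

\begin{prop}\label{flopiso}
The functor $\Phi$ induces an isomorphism from $M_{0-}(v)$ on $Y$ to $M_{0+}(v)$ on $Y^+$.
\end{prop}
\begin{proof}
By Lemma \ref{slopes}, the two spaces parameterise the sheaves $I\in{}^p\cT$ with $I_{\tor}\in{}^p\cF$, for $p=0$ and $p=-1$ respectively. These are exactly the rank one objects of ${}^p\!\Per$ which receive no nonzero map from a rank zero object of ${}^p\!\Per$. Indeed, the latter condition kills the subobject $\cH^{-1}(I)[1]$, and then says that $\Hom({}^p\cT,I_{\tor})=0$. This description is preserved by $\Phi$, and hence so are flat families.

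By Hartogs' theorem, trivialising the determinant of a family is the same as trivialising it over $Y^\circ$, where $\Phi$ is the identity. By the moving lemma, $[\O_Y]-[I]$ is a combination in $K$-theory of structure sheaves of curves and points lying in $Y^\circ$. So $\Phi$ preserves the class.
\end{proof}

\subsection{Moduli}

\begin{lem}\label{bounded}
For given $a$ and $n$, the subschemes $\Gamma\subset Y$ with $\dim\Gamma\le1$, $H_X\cdot[\Gamma]\le a$ and $\chi(\O_\Gamma)\le n$ form a bounded family.
\end{lem}
\begin{proof}
Let $\Gamma_0\subset X$ be the scheme-theoretic image. The inclusion $\O_{\Gamma_0}\subset f_*\O_\Gamma$ has finite colength and $R^1f_*\O_\Gamma=0$. So $\Gamma_0$ has degree at most $a$ and Euler characteristic at most $n$, and moves in a bounded family. The scheme $f^{-1}(\Gamma_0)$ contains $\Gamma$ and has dimension at most one. Hence $H\cdot[\Gamma]$ is bounded.
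\end{proof}

In particular, each coefficient in \eqref{star} is a finite sum.

Let $\mathcal B(v)$ be the set of rank one sheaves of class $v$ with trivial determinant and $I_{\tor}\in{}^{-1}\cF$. Let $\Delta(v)$ be the set of classes $\alpha$ of sheaves in ${}^{-1}\cF$ such that $\mathcal B(v-\alpha)\ne\emptyset$. Note that $\Delta(v-\alpha)\subset\Delta(v)$ for $\alpha\in\Delta(v)$.

\begin{lem}\label{walls}
The family $\mathcal B(v)$ is bounded and $\Delta(v)$ is finite. Let $\mu_1<\dots<\mu_s=0$ include the slopes of all nonzero elements of $\Delta(v)$. Then $M_{\mu_1-}(v)=\Hilb_Y(v)$ and $M_{\mu_i+}(v)=M_{\mu_{i+1}-}(v)$.
\end{lem}
\begin{proof}
For $I\in\mathcal B(v)$ the quotient $I/I_{\tor}$ is an ideal sheaf $I_\Gamma$. As $\chi(I_{\tor})\le0$, Lemma \ref{bounded} applies to $\Gamma$. So $I_{\tor}$ has finitely many possible classes. Its slopes are at most zero, so it too is bounded. Each $\alpha\in\Delta(v)$ is the class of a summand of some $I_{\tor}$, whence $\Delta(v)$ is finite.

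Let $I'$ be the largest quotient of $I$ in ${}^{-1}\cF$. Then $I$ is $\mu$-semistable if and only if $\mu_{\max}(I_{\tor})\le\mu\le\mu_{\min}(I')$. If finite, each of these bounds is the slope of a semistable subobject or quotient $F$ of $I$. The corresponding quotient or kernel lies in $\mathcal B(v-\alpha)$, where $\alpha$ is the class of $F$. So the bounds are among the $\mu_i$, and the claims follow.
\end{proof}

Choose $m$ such that all sheaves in $\mathcal B(v)$ are $m$-regular, and put $V(-)=H^0(Y,-\otimes\O(mH))$. For $\alpha\in\Delta(v)$, the sheaves in $\mathcal B(v-\alpha)$ and the sheaves of class $\alpha$ in ${}^{-1}\cF$ are summands of sheaves in $\mathcal B(v)$. So they are $m$-regular too. Thus $V$ is exact on all the objects we shall meet, and defines vector bundles on their moduli stacks.

We use the following theorem of Alper, Halpern-Leistner and Heinloth \cite[Section 7.3]{AHH}. Take a locally noetherian, cocomplete, $\CC$-linear abelian category whose stack of objects is algebraic and locally of finite type. Let $p_v$ be an additive, locally constant function on objects, with values in a totally ordered abelian group, which vanishes in class $v$. If the objects of class $v$ all of whose subobjects have $p_v\le0$ form an open quasi-compact substack, then this substack has a separated good moduli space.

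\begin{prop}\label{gms}
The stack $\M_\mu(v)$ is open in the stack of sheaves with trivialised determinant, and has a proper good moduli space. The loci $M_{\mu\pm}(v)$ are proper algebraic spaces.
\end{prop}
\begin{proof}
Order $\mathbb R^3$ lexicographically. Put
\[ p=(H^2\cdot\ch_1,\ H_X\cdot\ch_2,\ \chi-\mu H\cdot\ch_2),\qquad p_v=p-p(v)\rk. \]
Then $\mu$-semistability says that $p_v\le0$ on subsheaves. This condition is stable under generisation, by properness of Quot schemes. It is also constructible. For (1) this is because the torsion and Harder-Narasimhan filtrations of a generic fibre spread out. For (2) it is because only quotients with class in $\Delta(v)$ need testing. So the condition is open. It is bounded by Lemma \ref{walls}, even after twisting by numerically trivial line bundles. Trivialising the determinant is an affine morphism of stacks. Hence $\M_\mu(v)$ has a separated good moduli space $\overline M_\mu(v)$.

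The frame bundle of $V$ is affine over an open subset of a Quot scheme, and so is quasi-projective. It is also affine over $\overline M_\mu(v)$, so we can do geometric invariant theory (GIT) relative to $\overline M_\mu(v)$. One-parameter degenerations of $I$ are weighted filtrations with one semistable graded piece of rank one, placed in weight zero, and all other pieces in $\cS_\mu$. By the Hilbert-Mumford criterion, $M_{\mu\pm}(v)$ is both the stable and the semistable locus of $(\det V)^{\pm1}$. The automorphisms of a point of $\M_\mu(v)$ are the invertible maps $1+\phi$ with $\phi$ traceless, so they form a connected group. Thus the $M_{\mu\pm}(v)$ are algebraic spaces, projective over $\overline M_\mu(v)$.

We prove properness by induction along the $\mu_i$, for all the classes $v-\alpha$ at once, starting from the Hilbert schemes. A semistable $I$ degenerates to $I/F\oplus F$, where $F$ is its largest subobject in $\cS_\mu$. So $\overline M_\mu(v)$ is covered by the images of the products of the $M_{\mu-}(v-\alpha)$ with projective moduli spaces of semistable exceptional sheaves. Hence $\overline M_\mu(v)$ is proper, and so is $M_{\mu+}(v)$.
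\end{proof}

The stack $\M=\M_\mu(v)$ is the truncation of a derived stack with tangent complex $\TT=R\Hom(I,I)_0[1]$ \cite{STV}. This complex has amplitude $[-1,2]$. The next lemma replaces the Calabi-Yau hypothesis.

\begin{lem}\label{ext3}
There is an isomorphism $\cH^2(\TT)\cong\cH^1(\LL_\M)$. The functional on $\cH^1(\LL_\M)$ given by an infinitesimal automorphism $\phi$ corresponds to the Serre pairing with $\phi\otimes\omega$.
\end{lem}
\begin{proof}
Take an affine scheme $S\to\M$ and put $\mathcal K=R\mathcal Hom(I,I)_0$ on $Y_S$. The $\O_S$-valued functionals on the two sheaves are $H^0(Y_S,\mathcal K\otimes\omega_Y)$ and $H^0(Y_S,\mathcal K)$ respectively. Over $Y^\circ$ the fibres of $I$ are torsion-free of rank one. So $\mathcal K$ has no cohomology sheaves in degrees $\le0$ on any fibre of $Y^\circ_S\to S$, and therefore none on $Y^\circ_S$. Both groups thus coincide with the corresponding groups with supports in $C$. These are identified by $\omega$, naturally in $S$.
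\end{proof}

The lemma is immediate for the stack of objects of $\cS_\mu$, with $\TT=R\Hom(F,F)[1]$.

\section{Virtual Classes}\label{sec:virtual}

Throughout this section we fix $\mu$, $v$ and $m$, and write $\cS=\cS_\mu$.

\subsection{Siebert's Formula}

Each of our stacks $\N$ is the quotient of a quasi-projective scheme by a linear action of a product of general linear groups. So it has a Fulton class $c_F(\N)$ in the product of its equivariant Chow groups \cite[Example 4.2.6]{Fu}. For a closed subscheme $N$ of a smooth scheme $A$ this is $c(T_A)\cap s(N,A)$. It is multiplicative for products, and $c_F(\N')=c(T_g)\cap g^*c_F(\N)$ for a smooth morphism $g\colon\N'\to\N$. For $\xi\in K^0(\N)$ we put
\[ [\N]_\xi:=\{c(-\xi)\cap c_F(\N)\}_{\rk\xi}. \]
We call $\xi$ \emph{admissible} if $c(-\xi)\cap c_F(\N)$ vanishes in dimensions below $\rk\xi$.

If the normal cone of $N\subset A$ is a subcone of a vector bundle $E$, then $\xi=T_A-E$ is admissible, and $[N]_\xi$ is the intersection of the cone with the zero section \cite[Example 4.1.8]{Fu}. This is Siebert's formula for the virtual class \cite{Si}. We note three consequences of the definitions.
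\begin{itemize}
\item For $g$ smooth, $[\N']_{\xi+T_g}=g^*[\N]_\xi$.
\item If moreover $\xi$ is admissible, then $[\N']_{\xi+T_g-\Omega_g}=e(\Omega_g)\cap g^*[\N]_\xi$.
\item If $\xi_1$ and $\xi_2$ are admissible, then $[\N_1\times\N_2]_{\xi_1+\xi_2}=[\N_1]_{\xi_1}\times[\N_2]_{\xi_2}$.
\end{itemize}

Let $\M$ be $\M_\mu(v)$ or a stack of objects of $\cS$. For a smooth quasi-projective morphism $\pi\colon\N\to\M$ we define
\begin{equation}\label{xi}
[\N]^{\vir}:=[\N]_\xi,\qquad \xi=\pi^*\TT+T_\pi-\Omega_\pi.
\end{equation}
For the Hilbert scheme this is the usual virtual class.

\subsection{Charts}\label{charts}

Suppose that $\N=[P/G]$, where $P$ is an algebraic space and $G$ is trivial or $\CC^*$. By Jouanolou's trick there is an equivariant torsor $g\colon P'\to P$ under a vector bundle, with $P'$ an affine scheme. To construct it, write $P$ as a free quotient of a quasi-projective scheme, choose an equivariant affine morphism from that scheme to a projective space $\PP$, and pull back the complement of the incidence divisor in $\PP\times\PP^\vee$. Pullback along such a torsor is an isomorphism on Chow groups.

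The smooth morphism $[P'/G]\to\M\times BG$ lifts to a smooth morphism of derived stacks. Indeed, the obstructions to lifting it along the Postnikov tower lie in higher coherent cohomology groups of $[P'/G]$, which vanish. Present the resulting derived affine scheme by a semi-free equivariant commutative dg algebra. Its generators in degrees $0,-1,-2,\dots$ are dual to finite-dimensional representations $A,E_1,E_2,\dots$ of $G$. The differential provides equivariant polynomial maps
\[ s\colon A\to E_1,\qquad \mathsf b\colon A\to\Hom(E_1,E_2),\qquad \mathsf bs=0, \]
and $P'$ is the zero scheme of $s$.

On $P'$ the tangent complex $A\to E_1\to E_2\to\cdots$ has amplitude $[0,2]$. So $K=\ker(E_2\to E_3)$ is a direct summand of $E_2\otimes\O_{P'}$. Omitting pullbacks, we have
\begin{equation}\label{kclass}
\coker(\mathsf b\colon E_1\to K)=\cH^2(\TT),\qquad A-E_1+K=\TT+T_\pi+T_g+\dim G.
\end{equation}
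There is an exact sequence $\Omega_\pi\to\cH^1(\pi^*\LL_\M)\to\cH^1(\LL_\N)\to0$. Using Lemma \ref{ext3} and the fact that $P'$ is affine, we lift its first arrow to an equivariant map $w\colon\Omega_\pi\to K$. Then
\begin{equation}\label{cokernel}
\coker\big((\mathsf b,w)\colon E_1\oplus\Omega_\pi\to K\big)=g^*\cH^1(\LL_\N)=
\begin{cases}0&\text{if $G$ is trivial,}\\ g^*\O_{P^G}&\text{if }G=\CC^*.\end{cases}
\end{equation}

\begin{lem}\label{admissible}
If $\N$ is an algebraic space, then the class $\xi$ of \eqref{xi} is admissible.
\end{lem}
\begin{proof}
Take $G$ trivial. By \eqref{cokernel}, $E=\ker(\mathsf b,w)$ is a vector bundle. It contains the normal cone of $P'\subset A$, since $\mathsf bs=0$. By \eqref{kclass}, $A-E=\xi+T_g$.
\end{proof}

\subsection{Flags}

Let $r$ be the rank of $V$ on $\M_\mu(v)$. Put $d_\alpha=\dim V(F)$ for $F\in\cS$ of class $\alpha$. For $0\le\ell\le r$, let $M^\ell(v)$ parameterise the $I\in\M_\mu(v)$ with an $\ell$-dimensional subspace $U\subset V(I)$ such that
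\begin{itemize}
\item $U\cap V(F)=0$ for each subobject $F\in\cS$ of $I$;
\item $U\to V(F)$ is nonzero for each nonzero quotient $F\in\cS$ of $I$.
\end{itemize}
We put $Q=V/U$. Note that $M^0(v)=M_{\mu+}(v)$ and $M^r(v)=M_{\mu-}(v)$.

Let $J(\alpha)$ be the space of Joyce-Song pairs \cite{JS}. These are sheaves $F\in\cS$ of class $\alpha\ne0$, with a vector in $V(F)$ which lies in $V(F')$ for no proper subobject $F'\in\cS$. This space is a GIT quotient, proper over the moduli space of semistable sheaves. The class \eqref{xi} on $J(\alpha)$ has dimension zero.

To compare $M^{\ell-1}(v)$ with $M^\ell(v)$, consider the bundle over $\M_\mu(v)$ of flags $U\subset U'\subset V$ of dimensions $\ell-1$ and $\ell$. Put $L=U'/U$. For rational $c\in(-1,r)$, let $\N_c$ be the semistable locus of the relatively ample class $(\det U)^{-r-1}\otimes L^{-c}\otimes\det(V/U')$. It has a proper good moduli space.

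\begin{lem}\label{flags}
\begin{enumerate}
\item The $M^\ell(v)$, and the $\N_c$ with $c\notin\Z$, are proper algebraic spaces. The stack $\N_c$ changes only at integers.
\item For $c<0$, $\N_c$ is the bundle of lines in $Q$ over $M^{\ell-1}(v)$. For $c>r-1$, it is the bundle of hyperplanes in the tautological subspace over $M^\ell(v)$.
\item Let $c\in\Z$, and let $P$ be the frame bundle of $L$ over $\N_c$, with its action of $G=\CC^*$. Then $P$ is an algebraic space, and $G$ acts freely away from the fixed locus, which is
\[ Z=\coprod_{d_\alpha=c+1}M^{\ell-1}(v-\alpha)\times J(\alpha). \]
\end{enumerate}
\end{lem}
\begin{proof}
Let $F\in\cS$ be a nonzero subobject or quotient of $I$. Let $d_1,d_2,d_3$ be the dimensions of the graded pieces of the induced flag in $V(F)$, and put $\theta(F)=(r+1)d_1+cd_2-d_3$. By the Hilbert-Mumford criterion, semistability means that $\theta\le0$ on subobjects and $\theta\ge0$ on quotients. Now $\theta(F)>0$ if $d_1>0$, and $\theta(F)<0$ if $d_1=d_2=0$. In the remaining case $\theta(F)=c+1-\dim V(F)$. Likewise $M^\ell(v)$ is the stable and semistable locus for the weights $(r+1,-1)$ on the Grassmann bundle. Stabilisers are connected, because preserving a flag or a vector of $L$ is a linear condition on $\phi$ in $1+\phi$. This proves (1) and (2).

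A nontrivial one-parameter group of automorphisms of a point of $\N_c$ splits off summands in $\cS$, one for each nonzero weight, and each has $\theta=0$. Such a summand has $d_1=0$ and $d_2=1$. So there is exactly one, and the group acts nontrivially on $L$. Now $P$ is affine over $\N_c$, so it has a good moduli space, and its closed points have connected reductive stabilisers. We have just seen that these contain no torus. Hence $P$ is an algebraic space. The stabilisers of $G$ on $P$ are connected, so they are trivial or all of $G$.

A family in $P^G$ splits by weights as $(I_1,U)\oplus(F,L)$, with $F$ of weight one and $\dim V(F)=c+1$. The determinant of $F$ is canonically trivial. The sum is semistable if and only if both summands are. This says that they lie in $M^{\ell-1}(v-\alpha)$ and $J(\alpha)$.
\end{proof}

\subsection{A Residue Formula}

Fix an integer $c$. Let $\N_<$ and $\N_>$ be the spaces for nearby smaller and larger parameters, and let $z=c_1(L)$ be the equivariant parameter of $G$. On the component of $Z$ indexed by $\alpha$ put
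\[ \Theta=R\Hom(F,I_1)+V(F)^\vee\otimes U-Q. \]
Serre duality and $\omega$ give $R\Hom(I_1,F)=R\Hom(F,I_1)^\vee[-3]$. The moving part of $T_\pi$ is $\Hom(U,V(F))+\Hom(L,Q)$. Hence the class $\xi$ of \eqref{xi} satisfies
\begin{equation}\label{moving}
\xi^\mov=\Theta^\vee\otimes L-\Theta\otimes L^{-1}.
\end{equation}
Its fixed part is the sum of the classes \eqref{xi} of the two factors. By Lemma \ref{admissible}, $[Z]_{\xi^\fix}$ is therefore $[M^{\ell-1}(v-\alpha)]^{\vir}\times[J(\alpha)]^{\vir}$ on this component. We denote it by $[Z]^{\vir}$.

\begin{prop}\label{residue}
For every $D\in H^*(\N_c)$,
\[ \int_{[\N_>]^{\vir}}D-\int_{[\N_<]^{\vir}}D=\Res_z\int_{[Z]^{\vir}}(-1)^{\rk\Theta}\,D\cdot\sum_{j\ge0}\frac{j!\ch_j(\Theta)}{z^{j+1}}. \]
\end{prop}
\begin{proof}
Regard $\rho=[\N_c]_\xi$ as an equivariant class on $P$. We do not claim that $\xi$ is admissible here. By the localisation theorem \cite{EG}, $\rho$ is the pushforward of a unique class $\loc(\rho)\in A_*(Z)[z^{\pm1}]$.

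The spaces $\N_<$ and $\N_>$ are the two GIT quotients of $P$. The first retains the points which leave $Z$ in directions of weight $z$, since there $F$ remains a subobject. The relative GIT quotient $\overline P$ of $P\times\PP^1$ is proper. It is the union of $P$ with fixed divisors $\N_<$ and $\N_>$, whose normal weights are $-z$ and $z$. Pull $D\cap\rho$ back along the smooth morphism $[\overline P/G]\to[P/G]$. Its integral is a polynomial in $z$ and has no residue. So localisation gives
\[ \int_{[\N_<]^{\vir}}D-\int_{[\N_>]^{\vir}}D=\Res_z\int_ZD\cap\loc(\rho). \]
Let $\mathsf u$ be the standard character of a second torus $G'=\CC^*$, and put $u=c_1(\mathsf u)$. We shall prove that
\begin{equation}\label{polar}
\loc(\rho)\equiv\frac12\frac{\partial}{\partial u}\Big|_{u=0}\frac{[Z]^{\vir}}{e(\xi^\mov\otimes\mathsf u)}\mod A_*(Z)[z].
\end{equation}
This suffices. Indeed, if $y_i$ are the Chern roots of $\Theta$, counted with signs, then by \eqref{moving} the factor multiplying $[Z]^{\vir}$ is
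\[ \frac12\frac{\partial}{\partial u}\Big|_{u=0}\prod_i\frac{u-(z-y_i)}{u+(z-y_i)}=(-1)^{\rk\Theta-1}\sum_i\frac1{z-y_i}. \]

Take a chart as in Subsection \ref{charts}. Put $Z'=g^{-1}(Z)$ and $Z''=(P')^G$. Then $Z''\to Z$ is a torsor under $T_g^\fix$, and $Z'$ is the total space of $B=T_g^\mov$ over $Z''$. We identify $A_*(Z'')$ with $A_*(Z)$.

\smallskip\noindent\emph{Step 1: a function of degree $-2$.}
Let $R$ be the quotient of our dg algebra by the generators of nonzero weight, so that $\pi_0R=\O(Z'')$. Over $R$ the universal object splits by weights, and its summand $F$ of weight one is supported on $C$. So $\det F$ is trivialised over $Y^\circ$. Over $\pi_0R$ this trivialisation extends uniquely across $C$.

In characteristic zero the logarithm identifies the connected cover of the units of a connective commutative dg algebra with the connected cover $\tau_{\ge1}$ of the algebra, naturally \cite[Section 2]{Re}. Hence $\det F$ defines a class in $H^1_C(Y,\O_Y\otimes\tau_{\ge1}R)$. Applying
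\[ R\Gamma_C(Y,\O_Y)\xrightarrow{\ \omega\ }R\Gamma(Y,\omega_Y)\longrightarrow\CC[-3] \]
we obtain an element $\eta\in\pi_2R$.

Its derivative $d\eta\colon\cH^2(\TT)|_{Z''}\to\O_{Z''}$ is computed by evaluating on maps $R\to\pi_0R\oplus\pi_0R[2]$. The logarithm is the identity on a square-zero ideal, and the derivative of the determinant is the trace \cite{STV}. So, up to sign, $d\eta$ is the Serre pairing with $\mathrm{id}_F\otimes\omega$. Now $\mathrm{id}_F$ is an infinitesimal automorphism of the flagged object. By Lemma \ref{ext3}, $d\eta$ is surjective and kills the image of $\Omega_\pi$.

\smallskip\noindent\emph{Step 2: a syzygy vanishing on $A^\fix$.}
Represent $\eta$ by a polynomial in the generators of weight zero, and regard it as an element of the whole dg algebra. Its differential has degree $-1$, so it is an equivariant map $\sigma_1\colon A\to E_1^\vee$ with $\sigma_1s=0$. Since $\eta$ is closed in $R$, the map $\sigma_1$ vanishes on all of $A^\fix$. Let $\eta_1\colon A\to E_2^\vee$ be the part of $\eta$ which is linear in the generators of degree $-2$. Then $\sigma_1=\eta_1\mathsf b$ on $P'$, and $\eta_1$ induces $d\eta$ on $Z''$.

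Add a common summand to $\Omega_\pi$ and $K$, on which $w$ is the identity and $\eta_1$ is zero, so that $E'=E_1\oplus\Omega_\pi$ becomes a constant representation. We regard $s$ as a map to $E'$. By Step 1, $\eta_1w$ vanishes on $Z''$. So it extends to an equivariant map $\sigma_2$ on $A$ which vanishes on $A^\fix$. Put $\sigma=(\sigma_1,\sigma_2)$.

At a point of $Z''$, the image of $(\mathsf b,w)$ is the hyperplane $K'=\ker(\eta_1|_K)$, by \eqref{cokernel} and Step 1. Replace $A$ by an invariant principal open neighbourhood of $Z''$, and shrink $P'$ and $Z'$ accordingly. We may then assume that $\eta_1$ splits $K$ as $K'\oplus\O$, and that the component $E'\to K'$ is surjective. Call its kernel $E$. To summarise:
\begin{enumerate}
\item[(i)] There is an equivariant matrix $\mathsf c$ on $A$ with $\mathsf cs=0$. On $P'$ its image is a direct summand and its kernel is $E$. (Compose $\mathsf b$, and any extension of $w$, with any extension of the projector onto $K'$.)
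\item[(ii)] $\sigma s=0$ and $\sigma|_{A^\fix}=0$. By \eqref{cokernel}, the zero scheme of $\sigma|_E$ is $Z'$.
\item[(iii)] $A-E=\xi+T_g$, by \eqref{kclass}.
\end{enumerate}

\smallskip\noindent\emph{Step 3: deformation to the normal cone.}
Write points of $A$ as $(y,x)$, with $y$ fixed and $x$ moving. Let $\tilde A=\{(y,x,\lambda):(y,\lambda x)\in A\}$. On any representation of $G$, let $\Lambda$ act as $1$ on the fixed part and as $\lambda$ on the moving part. For an equivariant matrix $\mathsf a$ on $A$ put
\[ \tilde{\mathsf a}=\Lambda^{-1}\mathsf a(y,\lambda x)\Lambda. \]
This is regular on $\tilde A$, because functions of nonzero weight lie in the ideal $(x)$. Let $\tilde P\subset\tilde A$ be the zero scheme of $\tilde s=\Lambda^{-1}s(y,\lambda x)$. Let $G'$ act with weight $1$ on $x$ and on the moving parts of all representations, and with weight $-1$ on $\lambda$. Everything is $G\times G'$-equivariant, and the quotient by $G'$ of $\tilde P\cap\{\lambda\ne0\}$ is $P'$.

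The operation $\mathsf a\mapsto\tilde{\mathsf a}$ is multiplicative. It sends matrices vanishing on $P'$ to matrices vanishing on $\tilde P$. By (i), $\mathsf c\mathsf c'\mathsf c=\mathsf c$ on $P'$ for some equivariant $\mathsf c'$. The same relation then holds for $\tilde{\mathsf c}$ on $\tilde P$. So $\tilde E=\ker\tilde{\mathsf c}$ is a vector bundle there. As $\tilde{\mathsf c}\tilde s=0$, the section $\tilde s$ makes $T_{\tilde A}\to\tilde E$ into a perfect obstruction theory on $\tilde P$. The $G$-fixed locus is $Z''\times\mathbb A^1$.

We only need to work modulo $u^2$, so we replace $BG'$ by $\PP^1$. Virtual localisation \cite{GP}, Siebert's formula and (iii) give
\begin{equation}\label{gp}
\loc[\tilde P]^{\vir}=\frac{[Z]^{\vir}}{e(\xi^\mov\otimes\mathsf u)\,e(B\otimes\mathsf u)}\quad\text{in }A_*(Z)[z^{\pm1},u]/(u^2).
\end{equation}

\smallskip\noindent\emph{Step 4: dividing by $2u$.}
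Invariant functions which vanish on $A^\fix$ lie in $(x)^2$. So by (ii) the map $\hat\sigma=\lambda^{-2}\sigma(y,\lambda x)\Lambda$ is regular on $\tilde A$. It defines a map $\tilde E\to\mathsf u^2$. This map kills the normal cone of $\tilde P\subset\tilde A$, because $\hat\sigma\tilde s=0$.

Let $\tilde Z\subset\tilde P$ be the closure of the locus where $\lambda\ne0$ and $(y,\lambda x)\in Z'$. This is the deformation of $Z'$ to the normal cone of $Z''$. So it is a neighbourhood of the zero section in the bundle $B\otimes\mathsf u$ over $Z''\times\mathbb A^1$.

We claim that $\hat\sigma|_{\tilde E}$ is surjective away from $\tilde Z$. For $\lambda\ne0$ this is (ii). A point of $\tilde P$ with $\lambda=0$ consists of $y\in Z''$ and $x\in(T_yP')^\mov$. The fibre of $\tilde E$ there contains $E_y^\mov$, and on this subspace $\hat\sigma$ is the derivative of $\sigma|_E$ in the direction $x$. That derivative vanishes on $E_y^\fix$ by equivariance. So if $\hat\sigma|_{\tilde E}$ vanishes at the point, then $x$ is tangent to $Z'$ by (ii). Hence $x\in B_y$, which proves the claim.

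Put $\tilde\rho=[\tilde P]_{T_{\tilde A}-\tilde E+\mathsf u^2}$. Where $\lambda\ne0$ this is $g^*\rho$, so $\loc(\tilde\rho)|_{u=0}=\loc(\rho)/e(B)$. Away from $\tilde Z$, it is the intersection of the normal cone with the zero section of the bundle $\ker(\hat\sigma|_{\tilde E})$. Therefore $2u\tilde\rho-[\tilde P]^{\vir}$ is pushed forward from $\tilde Z$. Every class on $\tilde Z$ is pulled back from $Z''\times\mathbb A^1$. So its localisation becomes polynomial in $z$ after multiplication by $e(B\otimes\mathsf u)$. With \eqref{gp} we obtain
\[ 2u\,e(B\otimes\mathsf u)\loc(\tilde\rho)\equiv\frac{[Z]^{\vir}}{e(\xi^\mov\otimes\mathsf u)}\mod A_*(Z)[z,u]/(u^2). \]
The coefficient of $u$ is \eqref{polar}.
\end{proof}

\section{Identities}

\subsection{A Recursion}

We keep $\mu$, $v$ and $m$ fixed. For power series $h=\sum h_jz^j$ and $a$, a $K$-theory class $\Xi$ and a vector bundle $U$ with Chern roots $l_i$, put
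\[ h[\Xi]=\sum_jj!\,h_j\ch_j(\Xi),\qquad a(U)=\prod_ia(l_i),\qquad a_h(U)=\frac{d}{d\epsilon}\Big|_{\epsilon=0}(a+\epsilon h)(U). \]
Thus $h[U]=\sum h(l_i)$ and $a_{ah}(U)=h[U]\,a(U)$. For a tautological insertion $D$ write
\[ \langle D\rangle=\sum_{v',\ell}q^{v'}(-1)^{\rk U\cdot\rk Q}\int_{[M^\ell(v')]^{\vir}}D. \]
Identities between such series are to be read in the coefficient of $q^v$. This involves only the finitely many classes $v'=v-\alpha$, for all of which our $m$ is large enough. Until the end of Subsection \ref{onewall}, $\alpha=(\beta,k)$ runs over the classes of nonzero objects of $\cS$.

Let $R_\alpha=R\Hom(F,I)$, for a fixed $F$ of class $\alpha$. Since $K_Y\cdot\beta=0$, Grothendieck-Riemann-Roch gives
\begin{equation}\label{grr}
h[R_\alpha]=\p(h\cdot\ch^\vee\!\alpha),\qquad\rk R_\alpha=k.
\end{equation}
Put
\[ W_\alpha=(-1)^{d_\alpha+k}\deg[J(\alpha)]^{\vir}\,q^\alpha\exp\Big(\int_Yt\cdot\ch\alpha\Big). \]

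\begin{prop}\label{recursion}
Let $D=e^{\p(t)}$, let $a$ and $h$ be power series in $z$, and let $b$ be a scalar. Then
\[ \Big\langle D\big(a_h(U)\,b^{\rk Q}-a(U)\,h[Q]\,b^{\rk Q-1}\big)\Big\rangle
=-\sum_\alpha\Big\langle D\,a(U)\,b^{\rk Q}\,\big(hW_\alpha b^{d_\alpha-1}\big)[R_\alpha+d_\alpha U-Q]\Big\rangle. \]
\end{prop}
\begin{proof}
Fix $\ell\ge1$, and let $\varphi$ be the dimension of the variety of flags $U\subset U'\subset V$. Integrate
\[ (-1)^\varphi D\,a(U)\,h(c_1(L))\,b^{r-\ell} \]
over $[\N_c]^{\vir}$. For $c>r-1$ and for $c<0$, the space $\N_c$ is a projective bundle, by Lemma \ref{flags}. Its virtual class is the pullback of that of the base, times the Euler class of the relative cotangent bundle. Pushing forward against the Euler class of the relative tangent bundle sums over the choices of a Chern root. So we obtain the term in $M^\ell(v)$ of the first summand on the left, and the term in $M^{\ell-1}(v)$ of the second.

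The difference is the sum of the jumps of Proposition \ref{residue}. As $[J(\alpha)]^{\vir}$ has dimension zero, we may restrict the integrand to a point of $J(\alpha)$. There the universal object is $I_1\oplus(F\otimes L)$, with $F$ constant. So $D$ becomes $D\exp(\int_Yt\cdot\ch\alpha)$, and $\Theta$ becomes $R_\alpha+d_\alpha U-Q$. The residue turns a power series in $z$ into its value on $[\Theta]$. Finally, with $U$ and $Q$ now the bundles on $M^{\ell-1}(v-\alpha)$,
\[ r-\ell=\rk Q+d_\alpha-1,\qquad \varphi+\rk\Theta\equiv\rk U\cdot\rk Q+d_\alpha-1+k\pmod2. \]
Summing over $\ell$ gives the claim.
\end{proof}

\subsection{Crossing a Wall}\label{onewall}

Following Joyce and Song \cite{JS}, define rational numbers $\nu_\alpha$ by
\begin{equation}\label{nu}
1+\sum_\alpha\deg[J(\alpha)]^{\vir}q^\alpha=\exp\Big(\sum_\alpha(-1)^{d_\alpha-1}d_\alpha\nu_\alpha q^\alpha\Big).
\end{equation}
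Define $\DT^{\mu\pm}(t)$ like $\DT_Y(t)$, using the spaces $M_{\mu\pm}$.

\begin{teo}\label{wall}
The number $\nu_\alpha$ is independent of $m\gg0$, and is unchanged by twisting $\alpha$ with $\O(H)$. We have
\[ \DT^{\mu+}(t)=\DT^{\mu-}\Big(t+\sum_\alpha\nu_\alpha\e_\alpha(t)\Big). \]
\end{teo}
\begin{proof}
We first prove the formula in the coefficient of $q^v$, using any $m$ which is large enough for $v$. Regard $b$ as a variable and put
\[ W=1+\sum_\alpha W_\alpha b^{d_\alpha},\qquad S_b=\sum_\alpha\nu_\alpha b^{d_\alpha}\e_\alpha(t). \]
Moving the terms in $U$ and $Q$ to the left, and using \eqref{grr}, Proposition \ref{recursion} reads
\begin{multline*}
\Big\langle D\big(a_{h(1+a\partial_bW)}(U)\,b^{\rk Q}-a(U)\,(hW)[Q]\,b^{\rk Q-1}\big)\Big\rangle\\
=-\Big\langle D\,a(U)\,b^{\rk Q}\,\p\Big(h\sum_\alpha W_\alpha b^{d_\alpha-1}\ch^\vee\!\alpha\Big)\Big\rangle.
\end{multline*}
It holds for every class $v-\alpha$, so we may let $a$, $h$ and $t$ depend on the $q^\alpha$. We choose
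\[ h=\frac1W,\qquad a=\frac{1-b}W. \]
Then $hW=1$ and $h(1+a\partial_bW)=-\partial_ba$. So the left hand side is $-\langle D\,\partial_b(a(U)b^{\rk Q})\rangle$. By \eqref{nu},
\[ \log W=\sum_\alpha(-1)^{k-1}d_\alpha\nu_\alpha b^{d_\alpha}q^\alpha\exp\Big(\int_Yt\cdot\ch\alpha\Big). \]
Applying the derivation $q^\alpha\mapsto q^\alpha\ch^\vee\!\alpha$ shows that the argument of $\p$ on the right is $\partial_bS_b$. Hence
\begin{equation}\label{ode}
\big\langle D\,\partial_b\big(a(U)b^{\rk Q}\big)\big\rangle=\big\langle D\,a(U)\,b^{\rk Q}\,\p(\partial_bS_b)\big\rangle.
\end{equation}

The series $W$ and $S_b$ depend only on the components of $t$ in $H^0\oplus H^2$, while $S_b$ takes values in $H^4\oplus H^6$. So \eqref{ode} remains true with $D=\exp\p(t+S_1-S_b)$. It then says that
\[ \big\langle e^{\p(t+S_1-S_b)}\,a(U)\,b^{\rk Q}\big\rangle, \]
whose coefficient of $q^v$ is a polynomial in $b$, does not depend on $b$. At $b=1$ we have $a=0$, so only $U=0$ contributes, and we get $\DT^{\mu+}(t)$. At $b=0$ we have $a=1$, only $Q=0$ contributes, and we get $\DT^{\mu-}(t+S_1)$.

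It remains to show that $m$ plays no role. Let $v$ be an integer combination of classes of objects of $\cS$, and take $I\in\M_\mu(v)$ with $I/I_{\tor}=I_\Gamma$. The function $\chi-\mu H\cdot\ch_2$ takes the same value on $I_{\tor}$ and on $\O_\Gamma$. It is at most zero on the first, and positive on the second unless $\Gamma$ is empty. So $\Gamma$ is empty and $I_{\tor}\in\cS$. Hence $M_{\mu-}(v)$ is empty for $v\ne0$, and is a point of virtual degree one for $v=0$. Now $\p_0(\pt)=1$ and $\p_0(\beta)=0$. So our formula at $t=0$ gives
\[ 1+\sum_\alpha\deg[M_{\mu+}(\alpha)]^{\vir}q^\alpha=\exp\Big(\sum_\alpha(-1)^{k-1}k\,\nu_\alpha q^\alpha\Big). \]
Thus $\nu_\alpha$ is independent of $m\gg0$ when $k>0$. Replacing $F$ by $F(-H)$ and $m$ by $m+1$ does not change the spaces $J$. This proves the invariance under twisting, and the independence of $m$ for all slopes.
\end{proof}

\subsection{Main Identity}

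\begin{teo}\label{main}
In Situation \ref{situation} the identity \eqref{star} holds. Moreover $\DT_{\exc}(Y^+)=\DT^\vee_{\exc}(Y)$.
\end{teo}
\begin{proof}
Let $H^+$ be the sum of minus the strict transform of $H$ and a large multiple of $H_X$. It is very ample on $Y^+$, and $\jmath^*H^+\sim H$ near $C$. Use it to define the numbers $\nu^+$. The spaces $J$ and their classes \eqref{xi} depend only on the polarised formal neighbourhood of the exceptional locus. So $\jmath$ gives
\begin{equation}\label{symmetry}
\nu^+_{(\delta,k)}=\nu_{(-\delta,k)}\qquad\text{for $\delta>0$ on $Y$}.
\end{equation}

Apply Theorem \ref{wall} at each of the walls of Lemma \ref{walls}. The substitutions simply add up, since they alter only components of $t$ on which they do not depend. Hence
\begin{align*}
\DT_Y^{0-}(t)&=\DT_Y\Big(t+\sum_{\delta>0,\,k>0}\nu_{(-\delta,k)}\e_{-\delta,k}(t)\Big),\\
\DT_{Y^+}^{0+}(t^+)&=\DT_{Y^+}\Big(t^++\sum_{\delta>0,\,k\ge0}\nu^+_{(-\delta,k)}\e_{-\delta,k}(t^+)\Big).
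\end{align*}
The isomorphism of Proposition \ref{flopiso} preserves the $K$-theory class $\chi(\O_Y)-R\Hom(I,I)$, and so preserves virtual classes. By Grothendieck-Riemann-Roch it matches $\p(t^+)$ with $\p(\Phi^*t^+)$. So the two series above are equal. This is \eqref{star}, with $\nu_{(-\delta,k)}$ in place of $N_{\delta,k}$.

To identify the constants, set $t^+=0$ and keep only the contracted classes. We obtain
\[ \mathcal E\cdot\DT_{\exc}(Y)=\mathcal E^+\cdot\DT_{\exc}(Y^+),\qquad \mathcal E=\exp\sum_{\delta>0,\,k>0}(-1)^{k-1}k\,\nu_{(-\delta,k)}q^{(-\delta,k)}, \]
with $\mathcal E^+$ defined likewise. Each of the four series is $1$ plus terms with $n>0$. By Lemma \ref{bounded}, the series $\DT_{\exc}$ have finitely many terms for each $n$. So, for fixed $n$, the two products are supported on finitely many translates of two opposite cones. They therefore have finitely many terms for each $n$, and so do $\mathcal E$ and $\mathcal E^+$.

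We may now take logarithms, and separate the terms according to the sign of $H\cdot\beta$. This gives
\[ \DT_0(Y)=\DT_0(Y^+),\qquad\frac{\DT_{\exc}(Y)}{\DT_0(Y)}=\mathcal E^+,\qquad\frac{\DT_{\exc}(Y^+)}{\DT_0(Y^+)}=\mathcal E. \]
With \eqref{symmetry} this proves the second assertion. It also shows that $N_{\delta,k}=\nu_{(-\delta,k)}$ for $k>0$, on both $Y$ and $Y^+$. By Theorem \ref{wall} these numbers have period $H\cdot\delta$ in $k$, which settles the case $k=0$. As this holds for every $H$, the number $N_{\delta,0}$ does not depend on $H$.
\end{proof}

\begin{rmk}
For a single $(-1,-1)$-curve the spaces $J$ are Grassmannians, with virtual class the Euler class of the cotangent bundle. So \eqref{nu} gives $N_{j[C],jk}=1/j^2$, and the other $N_{\delta,k}$ vanish. The sum added to $t$ in \eqref{star} is then
\[ \sum_k\log\Big(1-(-1)^kq^{(-[C],k)}e^{\int_Yt\cdot([C]-k\,\pt)}\Big)\cdot([C]+k\,\pt). \]
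\end{rmk}

\subsection{Conclusion}

A compactly supported class on $Y^\circ$ defines a class on $Y$ and a class on $Y^+$. These correspond under $\Phi^*$, since the kernel of $\Phi$ is the diagonal over $Y^\circ$. Every class of degree at least three arises in this way.

\begin{cor}\label{ke}
If $t$ takes values in $H^*_c(Y^\circ)$, then
\[ \DT^\vee_{\exc}(Y)\cdot\DT_Y(t)=\DT^\vee_{\exc}(Y^+)\cdot\DT_{Y^+}(t)\qquad\text{and}\qquad\frac{\DT_Y(t)}{\DT_{\exc}(Y)}=\frac{\DT_{Y^+}(t)}{\DT_{\exc}(Y^+)}. \]
\end{cor}
\begin{proof}
The exponential in $\e_{-\delta,k}(t)$ equals $1$. So $\p(\e_{-\delta,k}(t))$ is the scalar $(-1)^{k-1}k\,q^{(-\delta,k)}$. Each substitution in \eqref{star} therefore multiplies the series by $\DT^\vee_{\exc}/\DT_0$. This gives the first identity. The second follows from the last assertion of Theorem \ref{main}.
\end{proof}

The second identity, together with the last assertion of Theorem \ref{main}, is \cite[Conjecture 1.5]{Ke}. For $Y$ Calabi-Yau and $t=0$, Behrend's theorem \cite{Be} turns the first identity into the main theorem of \cite{Ca}.

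Let now $Y$ and $Y'$ be $K$-equivalent smooth projective threefolds. They are connected by a chain of flops \cite[Theorem 4.6]{Ka}, all of whose members are smooth \cite{Ko}. Use the chain to identify their groups $H_2$ and $H^{\ge3}$. Write $F_Y(\beta,n;t)$ for the coefficient of $q^{(\beta,n)}$ in $\log\DT_Y(t)$.

\begin{cor}\label{kequiv}
The series $\DT_{Y'}$ is obtained from $\DT_Y$ by finitely many substitutions of the form \eqref{star} and their inverses. If $t$ takes values in $H^{\ge3}$, then
\[ F_Y(\beta,n;t)+F_Y(-\beta,n;t)=F_{Y'}(\beta,n;t)+F_{Y'}(-\beta,n;t). \]
If moreover $K_Y\cdot\beta\ne0$, then $F_Y(\beta,n;t)=F_{Y'}(\beta,n;t)$.
\end{cor}
\begin{proof}
It is enough to treat one flop. Exchanging $Y$ and $Y^+$ if necessary, put the unknown series on the left of \eqref{star}. The sum there has finitely many terms for each $k$, and the substitution is inverted by changing its sign.

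Now let $t$ take values in $H^{\ge3}$. Contracted classes have virtual dimension zero, so their part of $\DT_Y(t)$ is $e^{\int t_0}\DT_{\exc}(Y)$. Take logarithms in Corollary \ref{ke}. If $H_X\cdot\beta\ne0$ we get $F_Y(\beta,n;t)=F_{Y^+}(\beta,n;t)$. If $H_X\cdot\beta=0$, Theorem \ref{main} gives $F_Y(\beta,n;t)=F_{Y^+}(-\beta,n;t)$, and these vanish unless $K_Y\cdot\beta=0$.
\end{proof}

\section{Stable Pairs}

A \emph{pair} is a sheaf $E$ of dimension at most one with a section $s$. We associate with it the complex $I=[\O_Y\to E]$, placed in degrees $0$ and $1$, whose class is $([E],\chi(E))$. Define $\PT_Y(t)$ and $\PT_{\exc}(Y)$ as in the introduction, using the moduli spaces of stable pairs \cite{PT} and their universal complexes. Define $N'_{\delta,k}$ from $\PT_{\exc}$ in the way that $N_{\delta,k}$ was defined from $\DT_{\exc}/\DT_0$.

\begin{teo}\label{pt}
In Situation \ref{situation} we have $\PT_{\exc}(Y^+)=\PT^\vee_{\exc}(Y)$ and, for $t=\Phi^*t^+$,
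\[ \PT_Y\Big(t-\sum_{\delta>0,\,k\ge0}N'_{\delta,k}\,\e_{\delta,k}(t)\Big)=\PT_{Y^+}\Big(t^+-\sum_{\delta>0,\,k>0}N'^{\,+}_{\delta,k}\,\e_{\delta,k}(t^+)\Big). \]
In particular $\PT_Y(t)/\PT_{\exc}(Y)=\PT_{Y^+}(t)/\PT_{\exc}(Y^+)$ when $t$ takes values in $H^*_c(Y^\circ)$.
\end{teo}
\begin{proof}
Call a sheaf \emph{contracted} if its support has finite image in $X$. For $\mu\ge0$, call a pair $\mu$-semistable if
\begin{enumerate}
\item the nonzero contracted subsheaves of $E$ have slope $\le\mu$ (so that $E$ is pure);
\item $\coker s$ is contracted, and its nonzero quotients have slope $\ge\mu$.
\end{enumerate}
Subobjects in $\cS_\mu$ now mean subsheaves of $E$, and quotients mean quotients of $\coker s$. We take $V=H^0(E(mH))$. Adding $F$ to $E$ adds $F[-1]$ to $I$, so $F$ now counts with class $\alpha=([F],\chi(F))$. We check the results of the first section for pairs.

\smallskip\noindent\emph{Walls.}
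Let $\mathcal B(v)$ consist of the pairs which satisfy (2) for $\mu=0$. Then $\chi(\coker s)\ge0$, so Lemma \ref{bounded} bounds the image of $s$. The cokernel then has finitely many classes and nonnegative slopes. So $\mathcal B(v)$ is bounded. Define $\Delta(v)$ using pure exceptional sheaves with nonnegative Harder-Narasimhan slopes. It is finite as before.

A pair is $\mu$-semistable when $\mu$ lies between the largest slope of a contracted subsheaf of $E$ and the smallest slope of $\coker s$. If one of these bounds lies in $[0,\infty)$, it is the slope of an element of $\Delta(v)$. Thus there are finitely many walls, and for $\mu\gg0$ we have the stable pairs.

\smallskip\noindent\emph{Good moduli spaces.}
Apply \cite{AHH} to the abelian category of maps $W\otimes\O_Y\to E$, with $W$ a vector space. Use
\[ p=(-H_X\cdot[E],\ \chi(E)-\mu H\cdot[E]),\qquad p_v=p-p(v)\dim W. \]
Trivialising $W$ replaces trivialising the determinant. The automorphisms of a pair are the invertible maps $1+\phi$ with $\phi s=0$. The proof of Proposition \ref{gms} now applies. The induction descends from the projective moduli spaces of stable pairs, and splits off the largest quotient in $\cS_\mu$.

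\smallskip\noindent\emph{Deformation theory.}
The complexes $I$, and their twists by line bundles, lie in the tilt of $\operatorname{Coh}(Y)$ at the sheaves of dimension at most one. So $R\Hom(I,I)$ has amplitude $[0,3]$. We claim that $(E,s)\mapsto I$ is an \'etale morphism to the stack of complexes with trivialised determinant.

Put $\Sigma=C\cup\operatorname{supp}(\coker s)$, and let $I_S$ be a deformation of $I$ with trivialised determinant over an Artinian base. Away from $\Sigma$ it is a sheaf, invertible outside codimension two. So there it has a canonical map to $\det I_S=\O$. This map extends uniquely to $Y_S$ provided that $H^i_\Sigma(I^\vee)=0$ for $i\le1$.

Put $E^D=\mathcal Ext^2(E,\O_Y)$. By the triangle $\O_Y\to I^\vee\to E^D[-1]$, it is enough to show that $H^0_\Sigma(E^D)=0$. A nonzero section would generate a pure exceptional subsheaf $\O_\Gamma\subset E^D$. Dually, $E$ would have an exceptional quotient with $\chi\le-\chi(\O_\Gamma)<0$. But $\coker s\in{}^0\cT$ by Lemma \ref{slopes}, so $E\in{}^0\cT$ has no such quotient.

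The cone of $I_S\to\O$ is thus a flat deformation of $(E,s)$. This construction is inverse to $(E,s)\mapsto I$ on groupoids of deformations, which proves the claim. Lemma \ref{ext3} holds with the same proof. Indeed, over $Y^\circ$ we have a stable pair, for which $R\mathcal Hom(I,I)_0$ has no cohomology sheaves in degrees $\le0$ \cite[Section 1]{PT}.

\smallskip\noindent\emph{The flop.}
By Lemma \ref{slopes}, the spaces $M_{0-}$ (for $p=0$) and $M_{0+}$ (for $p=-1$) parameterise the maps $s\colon\O_Y\to E$ in ${}^p\!\Per(Y/X)$ with the following properties. The support of $E$ has dimension at most one. The map $s$ is surjective away from finitely many fibres of $f$. No nonzero map to $E$ comes from a perverse coherent sheaf supported on finitely many fibres. (The last condition forces $E$ to be a sheaf.) These properties are preserved by $\Phi$, so Proposition \ref{flopiso} holds for pairs.

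\smallskip
Section \ref{sec:virtual}, Proposition \ref{recursion} and the wall-crossing formula of Theorem \ref{wall} use only the facts just checked, with $F[-1]$ in place of $F$ as a summand of the universal complex. The numbers $\nu$ are given by \eqref{nu}, and we have seen that they are periodic and independent of $m$ for all slopes. Therefore
\[ \PT^{0+}(t)=\PT_Y\Big(t-\sum_{\delta>0,\,k>0}\nu_{(\delta,k)}\e_{\delta,k}(t)\Big), \]
and the same holds for $\PT^{0-}$ with $k\ge0$. The only pair in $M_{0+}$ with $E$ contracted is $E=0$. Setting $t=0$ thus gives $N'_{\delta,k}=\nu_{(\delta,k)}$. The isomorphism $\jmath$ matches these numbers on $Y$ and $Y^+$, and $\Phi$ matches $\PT^{0-}_Y$ with $\PT^{0+}_{Y^+}$. The last assertion follows as in Corollary \ref{ke}.
\end{proof}

\end{document}
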